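\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\IE{{\mathbb E}}
\def\IP{{\mathbb P}}
\def\IQ{{\mathbb Q}}
\def\IR{{\mathbb R}}
\def\IZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cV{{\mathcal V}}
\def\ve{\varepsilon}
\def\ov{\overline}
\def\wh{\widehat}
\def\wt{\widetilde}
\newcommand{\capa}{{\rm cap}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\nc}[1]{\overset{#1}{\nleftrightarrow}}
\newcommand{\co}[1]{\overset{#1}{\longleftrightarrow}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
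\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\bf DISCONNECTION OF ARBITRARY SETS\\ BY RANDOM INTERLACEMENTS AND RANDOM WALKS}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider random interlacements on $\IZ^d$, $d\ge3$, at a level $u$ below the critical level $u_*$ of their vacant set. We show that they disconnect a finite set $A$ from infinity with probability $\exp\{-(\sqrt{u_*}-\sqrt u)^2\,\capa(A)(1+o(1))\}$, provided that adding a boundary layer to $A$ does not change its capacity to leading order. Nothing else is assumed about $A$. The proviso cannot be dropped at any level, although the capacity gives the correct order of the cost for every finite set. As applications, we obtain the exact rate of disconnection, for random interlacements and for simple random walk, for the blow-up of every compact set, and for all large connected sets in $\IZ^3$. We also show that the conditioned interlacements are close in relative entropy to tilted interlacements.
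\end{abstract}

\section{Introduction}

For which sets does the capacity determine the cost of disconnection from infinity? For random interlacements and simple random walk on $\IZ^d$, $d\ge3$, this is known to be the case for large boxes, and for blow-ups of compact sets that have the same capacity as their interior. In this article we show that neither an interior nor a macroscopic shape is needed. We prove one estimate, valid for all finite sets and throughout the percolative regime, which identifies the cost to leading order as soon as the equilibrium measure of the set is spread out.

\medskip
We first recall what is known; definitions are given in Section 1. Let $\cI^u$ be the random interlacements at level $u$, governed by $\IP$, let $\cV^u=\IZ^d\setminus\cI^u$, and let $u_*\in(0,\infty)$ be the critical level for the percolation of $\cV^u$. Let $\cV$ be the complement of the range of the simple random walk, governed by $P_0$. Sznitman proved in Theorem 6.3 of \cite{Szn17} that for $b>1$ and $0<u<\ov u$,
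\begin{equation}\label{0.1}
\limsup_N\frac1{N^{d-2}}\log\IP\big[B(0,N)\nc{\cV^u}\partial_iB(0,bN)\big]\le-\frac1d\,(\sqrt{\ov u}-\sqrt u)^2\,\capa_{\IR^d}([-1,1]^d),
\end{equation}
where $\ov u\le u_*$ delimits a strongly percolative regime and $\capa_{\IR^d}$ is the Brownian capacity. In Remark 6.5 2) of the same article he asked whether, for suitably regular compact sets $K\subseteq\IR^d$ with discrete blow-up $K_N$,
\begin{align}
\lim_N\frac1{N^{d-2}}\log\IP[K_N\nc{\cV^u}\infty]&=-\frac1d\,(\sqrt{u_*}-\sqrt u)^2\,\capa_{\IR^d}(K),\quad0<u<u_*,\label{0.2}\\
\lim_N\frac1{N^{d-2}}\log P_0[K_N\nc{\cV}\infty]&=-\frac1d\,u_*\,\capa_{\IR^d}(K).\label{0.3}
\end{align}
Since $(NK)\cap\IZ^d$ may be empty when $K$ is thin, we follow \cite{LS14,Li26} and set
\begin{equation}\label{0.4}
K_N=\{x\in\IZ^d;\ d_\infty(x,NK)\le1\}.
\end{equation}
The lower bounds in (\ref{0.2}), (\ref{0.3}) were proved for all compact sets by Li and Sznitman \cite{LS14} and by Li \cite{Li17}, with a level $u_{**}\ge u_*$ in place of $u_*$. Nitzschner and Sznitman \cite{NS20} extended (\ref{0.1}) to general compact sets, with the capacity of the \emph{interior} $\mathring K$ on the right-hand side. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} then proved that $\ov u=u_*=u_{**}$. The rate of disconnection from an enclosing box is therefore known when $\capa_{\IR^d}(\mathring K)=\capa_{\IR^d}(K)$; see \cite{Li26} for a recent account. For a flat disc, or any other set with empty interior, the upper bound of \cite{NS20} is void.

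\medskip
Our results involve the equilibrium measure $e_A$ of a finite set $A\subseteq\IZ^d$, its total mass $\capa(A)$, and the quantity
\begin{equation}\label{0.5}
\chi(A)=\sum_xe_A(x)^2\ \le\ \capa(A).
\end{equation}
The main result, proved in Theorems \ref{thm:upper} and \ref{thm:lower}, is that for $0<u<u_*$, $\ve>0$, and \emph{every} finite set $A$,
\begin{equation}\label{0.6}
\Big|\log\IP[A\nc{\cV^u}\infty]+(\sqrt{u_*}-\sqrt u)^2\,\capa(A)\Big|\le\ve\,\capa(A)+c(u,\ve)\,\chi(A).
\end{equation}
Call a sequence of non-empty finite sets $A_n$ \emph{diffuse} if $\chi(A_n)/\capa(A_n)\to0$. By Lemma \ref{lem:chi} this is equivalent to $\capa(A_n\cup\partial A_n)\sim\capa(A_n)$. It follows from (\ref{0.6}) that
\begin{equation}\label{0.7}
\log\IP[A_n\nc{\cV^u}\infty]\sim-(\sqrt{u_*}-\sqrt u)^2\,\capa(A_n)\quad\mbox{for every diffuse sequence.}
\end{equation}
One might hope that (\ref{0.7}) holds whenever $\capa(A_n)\to\infty$. We show in Proposition \ref{prop:counter} that this is false for every $d\ge3$ and every $u\in(0,u_*)$. What remains true without any assumption is the order of the cost: the same two theorems give
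\begin{equation}\label{0.8}
e^{-c'(u)\,\capa(A)}\le\IP[A\nc{\cV^u}\infty]\le e^{-c(u)\,\capa(A)}\quad\mbox{for all finite $A$ and $0<u<u_*$.}
\end{equation}
(For the Gaussian free field, a related exponential bound on the capacity of a finite cluster is due to Panagiotis and Severo \cite{PS22}.)

\medskip
For the simple random walk, the analogue of the upper bound in (\ref{0.7}) holds for all diffuse sequences. The lower bound needs a further condition, because the walk has to travel to the various parts of $A_n$. We prove in Theorem \ref{thm:walk} that for $A_n\subseteq B(0,N_n)$,
\begin{equation}\label{0.9}
\log P_0[A_n\nc{\cV}\infty]\sim-u_*\,\capa(A_n),\quad\mbox{if}\quad\frac{\chi(A_n)}{\capa(A_n)}\,\log^{7d}\Big(2+\frac{N_n^{d-2}}{\capa(A_n)}\Big)\longrightarrow0.
\end{equation}
We give three applications in Section 7.
\begin{itemize}
\item[1)] The limits (\ref{0.2}) and (\ref{0.3}) hold for every compact set $K$ (Corollary \ref{cor:compact}). Thus the lower bounds of \cite{LS14} and \cite{Li17} are always sharp.
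\item[2)] When $d=3$, the asymptotics in (\ref{0.7}) and (\ref{0.9}) hold for every sequence of connected sets containing the origin with $|A_n|\to\infty$ (Corollary \ref{cor:connected}).
\item[3)] Along diffuse sequences, the law of the interlacements conditioned on disconnection has relative entropy $o(\capa(A_n))$ with respect to tilted interlacements of the kind introduced in \cite{LS14} (Theorem \ref{thm:gibbs}). For blow-ups of regular compact sets, the conditioned occupation-time profile was identified by Chiarini and Nitzschner \cite{CN20}.
\end{itemize}

We now sketch the proof of the upper bound. The arguments of \cite{Szn17,NS20}, and the recent work \cite{CMN26} on Gaussian fields, sum over the possible positions of a blocking interface. To keep the number of positions small, they work with boxes whose size grows with $N$, and retain only a porous part of the interface. We use boxes of a fixed size and do not sum over interfaces. Instead we condition on disconnection and write $J$ for its cost. The isomorphism theorem of \cite{Szn12b} expresses the occupation times through a Gaussian field. By Talagrand's transportation inequality \cite{Tal96}, the conditioned Gaussian field is an unconditioned one plus a random function $f$ with expected Dirichlet energy at most $J$. By a coupling due to Marton \cite{Mar86}, the local defects of the vacant set are no worse than typical ones, apart from $O(J)$ additional boxes. The isomorphism theorem was applied to disconnection in Section 7 of \cite{Szn15}, at the price of a non-optimal constant. Here it serves only to compare averages of occupation times, and no constant is lost.

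Every path from $A$ to infinity that avoids the typical defects must then meet one of the additional boxes, or a place where $f$ is large enough to lift the local level to about $u_*$. We integrate this constraint against the equilibrium current of $A$, diverted around the typical defects in the manner of \cite{AP96}. The diversion costs little energy because defects are rare. The additional boxes intercept little of the current when $\chi(A)$ is small compared with $\capa(A)$. The Cauchy--Schwarz inequality then gives the sharp lower bound on $J$.

\medskip
The article is organized as follows. Section 1 fixes notation, states the results that we quote, and proves three lemmas of potential theory. Section 2 relates the connectivity of the vacant set in a box to the occupation time of that box. Section 3 constructs the coupling for the conditioned interlacements, and Section 4 derives the upper bound. Section 5 proves the lower bound, Section 6 treats the simple random walk, and Section 7 contains the applications.

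\medskip
The letters $c,c'$ denote positive constants that may change from line to line, while $c_1,c_2$ are fixed. Constants depend only on $d$, unless other parameters are displayed or announced. Statement numbers in \cite{Szn17} refer to the arXiv version whose introduction is Section 0.

\section{Notation and preliminary results}

In this section we set up notation and state the results on which the article relies. We then prove Lemma \ref{lem:chi}, which serves for the lower bound, and Lemmas \ref{lem:coarse} and \ref{lem:flow}, which serve for the upper bound.

\medskip
Balls $B(x,r)$, distances and diameters in $\IZ^d$ refer to the sup-norm $|\cdot|_\infty$. We write $\partial U$ and $\partial_iU$ for the outer and inner vertex boundaries of $U$. Paths are nearest-neighbor, and $A\nc{V}A'$ means that no path in $V$ joins $A$ to $A'$. A set is $*$-connected if it is connected when points at sup-distance $1$ are declared adjacent.

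Under $P_x$, the process $X$ is the simple random walk with unit jump rate started at $x$. We write $H_U$, $T_U$ and $\wt H_U$ for the entrance time in $U$, the exit time from $U$, and the first time in $U$ from the first jump on. The Green function satisfies (see \cite{Law91})
\begin{equation}\label{1.1}
c\,(1+|x|_\infty)^{2-d}\le g(x)\le c'(1+|x|_\infty)^{2-d},\qquad g(x)\sim d\,g_{\IR^d}(x)\ \mbox{ as }x\to\infty,
\end{equation}
where $g_{\IR^d}(x)=c|x|^{2-d}$ is the Brownian Green function. We set $Gm=\sum_yg(\cdot-y)m(y)$ and $\langle m,f\rangle=\sum_xm(x)f(x)$. For a finite non-empty $A$,
\[
e_A(x)=P_x[\wt H_A=\infty]1_A(x),\qquad\ov e_A=e_A/\capa(A),\qquad h_A(x)=P_x[H_A<\infty]=Ge_A(x).
\]
The capacity of $B(0,r)$ is of order $r^{d-2}$, and $\capa(A)\ge c|A|^{(d-2)/d}$. Therefore
\begin{equation}\label{1.2}
\chi(A)\ge\capa(A)^2/|A|\ge c/\capa(A).
\end{equation}
For an edge $b=\{x,y\}$ let $|\nabla f|(b)=|f(x)-f(y)|$, and let $\cE(f)=\frac1{2d}\sum_b|\nabla f|(b)^2$. If $m$ has finite support and $f$ tends to $0$ at infinity, then
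\begin{equation}\label{1.3}
\cE(Gm)=\langle m,Gm\rangle,\qquad\langle m,f\rangle^2\le\langle m,Gm\rangle\,\cE(f).
\end{equation}
Set $\tau_A(t)=\int_0^te_A(X_s)\,ds$ and $\tau_A=\tau_A(\infty)$. By Kac's moment formula (see the proof of Lemma 1.1 of \cite{Szn17}),
\begin{equation}\label{1.4}
\mbox{for $x\in A$, $\tau_A$ is exponential with mean $1$ under $P_x$.}
\end{equation}
We also use Lemma 1.3 of \cite{Szn17}. If $\kappa\ge c$, $D\subseteq B(0,r)$, $U=B(0,\kappa r)$, $x\in D$ and $w\in\partial U$, then, for some $\vartheta$ with $|\vartheta|\le c'/\kappa$,
\begin{equation}\label{1.5}
\begin{split}
P_w[H_D<\wt H_{\partial U},\,X_{H_D}=x]&=P_x[T_U<\wt H_D,\,X_{T_U}=w]\\
&=e_D(x)\,P_0[X_{T_U}=w]\,(1+\vartheta).
\end{split}
\end{equation}

Random interlacements \cite{Szn10} are a Poisson point process of labeled, doubly infinite, continuous-time trajectories, with intensity $\nu(dw)\,du$. The trajectories with label at most $u$ have trace $\cI^u$ and occupation times $L^u=(L^u_x)_{x\in\IZ^d}$, so that $\cV^u=\{x;\,L^u_x=0\}$. Let $D$ be finite. The \emph{core} of a trajectory that meets $D$ is its part between the first entrance in $D$ and the last departure from $D$. By the definition of $\nu$ (see (1.34), (1.35) of \cite{Szn17}) and a last-exit decomposition,
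\begin{equation}\label{1.6}
\nu[\mbox{the core has discrete skeleton }(\pi_0,\dots,\pi_k)]=e_D(\pi_0)\,(2d)^{-k}\,e_D(\pi_k).
\end{equation}
Given the skeleton, the holding times are independent standard exponentials. Given the core, the reversed past and the future are independent walks from $\pi_0$ and $\pi_k$, conditioned on $\wt H_D=\infty$ and observed from their first jump on. The total mass in (\ref{1.6}) is $\capa(D)$, and we denote by $\Pi_D$ the normalized law of the core. By (\ref{1.4}), the integral of $e_D$ along a core with law $\Pi_D$ is a standard exponential. Hence
\begin{equation}\label{1.7}
\IE\big[e^{\lambda\langle e_D,L^u\rangle}\big]=\exp\Big\{u\,\capa(D)\,\frac\lambda{1-\lambda}\Big\},\quad\lambda<1.
\end{equation}

We quote the following results.

\medskip\noindent
{\bf Sharpness} (Theorem 1.2 of \cite{DGRST} and Theorem 1.1 of \cite{GRS}). There is $c_1\in(0,\frac12]$ such that for $v>u_*$ and $L\ge1$,
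\begin{equation}\label{1.8}
\IP[0\co{\cV^v}\partial_iB(0,L)]\le c(v)\,e^{-L^{c_1}},
\end{equation}
and such that for $\alpha<u_*$ and $L\ge1$, with probability at least $1-c(\alpha)e^{-L^{c_1}}$,
\begin{equation}\label{1.9}
\begin{array}{l}
\mbox{$\cV^\alpha\cap B(0,L)$ has a component of diameter at least $L/5$, and}\\
\mbox{for all $v\in[0,\alpha]$, any two components of $\cV^v\cap B(0,L)$ of diameter}\\
\mbox{at least $L/10$ are connected in $\cV^v\cap B(0,2L)$.}
\end{array}
\end{equation}

\noindent
{\bf Isomorphism} (Theorem 0.1 of \cite{Szn12b}). If $\psi$ is a centered Gaussian field with covariance $\frac12g(x-y)$, independent of $L^u$, then
\begin{equation}\label{1.10}
(L^u_x+\psi_x^2)_{x\in\IZ^d}\ \mbox{ has the same law as }\ \big((\psi_x+\sqrt u)^2\big)_{x\in\IZ^d}.
\end{equation}

\noindent
{\bf Transportation inequality} (Theorem 1.1 of \cite{Tal96}, after a linear change of variables). Write $\Ent(\cdot\,|\,\cdot)$ for relative entropy. If $\mu_0$ is a centered Gaussian law on $\IR^n$ with invertible covariance $\Sigma$, and $\mu$ is any law, there are $Z\sim\mu$ and $Z_0\sim\mu_0$ with
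\begin{equation}\label{1.11}
E\big[\langle Z-Z_0,\Sigma^{-1}(Z-Z_0)\rangle\big]\le2\,\Ent(\mu\,|\,\mu_0).
\end{equation}

The first lemma explains the meaning of $\chi(A)$. For $0<\ve\le\frac12$ we define the finite set
\begin{equation}\label{1.12}
\wh A=\{x;\ h_A(x)\ge1-\ve\}\supseteq A.
\end{equation}

\begin{lemma}\label{lem:chi}
For finite non-empty $A$ one has $\capa(\wh A)\le\capa(A)/(1-\ve)$, and
\begin{gather}
\big|\{y\in A;\ d(y,\IZ^d\setminus\wh A)\le r\}\big|\le c(\ve)\,r^{2d}\,\chi(A),\quad r\ge1,\label{1.13}\\
\chi(A)\le\capa(A\cup\partial A)-\capa(A)\le2\ve\,\capa(A)+c(\ve)\,\chi(A).\label{1.14}
\end{gather}
\end{lemma}

\begin{proof}
The first claim follows from $(1-\ve)\capa(\wh A)\le\langle e_{\wh A},h_A\rangle=\langle e_A,h_{\wh A}\rangle=\capa(A)$.

Let $y\in A$ and $x\notin\wh A$ be at distance at most $r$. By (\ref{1.1}) there is $R=c(\ve)r$ such that $g(y-w)-g(x-w)\le\frac\ve2g(y-w)$ for $w\notin B(y,R)$. Thus
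\[
\ve<h_A(y)-h_A(x)\le\tfrac\ve2+g(0)\,e_A(B(y,R)).
\]
By the Cauchy--Schwarz inequality, $\sum_{w\in B(y,R)}e_A(w)^2\ge c(\ve)r^{-d}$. Sum this over $y$. Each $w$ is counted at most $c(\ve)r^d$ times, which gives (\ref{1.13}).

Let $A'=A\cup\partial A$. We have $\capa(A')-\capa(A)=\cE(h_{A'}-h_A)$. Keeping only the edges between $A$ and $\partial A$, we see that this is at least $\sum_{x\in A}\frac1{2d}\sum_{x'\sim x}(1-h_A(x'))^2$. Since $e_A(x)=\frac1{2d}\sum_{x'\sim x}(1-h_A(x'))$ on $A$, Jensen's inequality gives the first bound in (\ref{1.14}). For the second, note that $|A'\setminus\wh A|\le c(\ve)\chi(A)$ by (\ref{1.13}) with $r=1$, and use the subadditivity of capacity.
\end{proof}

The second lemma transfers the problem to a coarser lattice. Given an integer $M\ge1$, a finite set $A$ and a function $f$, we define for $z\in\IZ^d$
\begin{equation}\label{1.15}
\Delta_z=\big(Mz+[0,M)^d\big)\cap\IZ^d,\qquad m(z)=e_A(\Delta_z),\qquad\ov f(z)=M^{-d}\sum_{x\in\Delta_z}f(x).
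\end{equation}

\begin{lemma}\label{lem:coarse}
One has $\cE(\ov f)\le M^{2-d}\cE(f)$ and $\sum_zm(z)^2\le M^d\chi(A)$. Moreover, for $\ve>0$,
\begin{gather}
M^{2-d}\langle m,Gm\rangle\le(1+\ve)\,\capa(A)+c(M,\ve)\,\chi(A),\label{1.16}\\
\sum_b|\nabla Gm|(b)^4\le c(M)\,\chi(A).\label{1.17}
\end{gather}
\end{lemma}

\begin{proof}
For a coordinate vector $e$ write $\partial_ef=f(\cdot+e)-f$. Then
\[
\partial_e\ov f(z)=M^{-d}\sum_{x\in\Delta_z}\sum_{0\le k<M}\partial_ef(x+ke).
\]
The first claim follows by applying the Cauchy--Schwarz inequality and summing over $z$ and $e$. The second claim is also the Cauchy--Schwarz inequality.

By (\ref{1.1}), $M^{2-d}g(z-z')\le(1+\ve)g(x-x')$ for $x\in\Delta_z$ and $x'\in\Delta_{z'}$, when $|z-z'|_\infty\ge c(\ve)$. These pairs contribute at most $(1+\ve)\langle e_A,Ge_A\rangle=(1+\ve)\capa(A)$ to the left side of (\ref{1.16}). The other pairs contribute at most $c(\ve)\sum_zm(z)^2$.

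Let $\phi=Gm$. Since $g(z-z')\le c(M)g(Mz-x')$ for $x'\in\Delta_{z'}$, we have $0\le\phi\le c(M)$. Set $v=\partial_e\phi$, which lies in $\ell^2$. Summation by parts and the bound $|s^3-t^3|\le\frac32|s-t|(s^2+t^2)$ give
\[
\|v\|_4^4=\sum_x\phi(x)\big(v(x-e)^3-v(x)^3\big)\le3\,\|\phi\|_\infty\,\|\partial_e\partial_e\phi\|_2\,\|v\|_4^2.
\]
The Fourier multiplier of $\partial_e\partial_eG$ is bounded by $2d$, so $\|\partial_e\partial_e\phi\|_2\le2d\|m\|_2$. This proves (\ref{1.17}).
\end{proof}

The third lemma is the classical decomposition of an acyclic flow into paths; see Section 3.1 of \cite{LP16}.

\begin{lemma}\label{lem:flow}
Let $m\ge0$ have finite support. There is a measure $\mu$ on infinite self-avoiding paths $\pi$ such that $\mu[\pi_0=z]=m(z)$ for all $z$, and $\mu[\pi\mbox{ uses }b]\le\frac1{2d}|\nabla Gm|(b)$ for all edges $b$.
\end{lemma}

\begin{proof}
For neighbors $x,y$ let $j(x,y)=\frac1{2d}(Gm(x)-Gm(y))_+$, and let $j(x)=\sum_yj(x,y)$. Then $j(x)=m(x)+\sum_yj(y,x)$. Run the Markov chain with transitions $j(x,y)/j(x)$ and initial measure $m$. By this identity the chain only visits points where $j(x)>0$, and, by induction on $n$, the expected number of visits to $x$ up to time $n$ is at most $j(x)$. So it jumps from $x$ to $y$ with measure at most $j(x,y)$. It is self-avoiding because $Gm$ strictly decreases along it.
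\end{proof}

\section{Open boxes and occupation times}

In this section we show that a box with subcritical average occupation time is very likely to carry a well-connected vacant set, whatever the configuration far from the box. This is Proposition \ref{prop:local}. It plays the part of the good boxes of Section 2 of \cite{Szn17}. The proof conditions on the endpoints of excursions, as in \cite{AP18}.

\medskip
Fix $\gamma\in(0,u_*)$, and choose $\beta,\alpha$ depending only on $\gamma$, with $\gamma<\beta<\alpha<u_*$. Set $\theta=\frac14\IP[0\co{\cV^\alpha}\infty]>0$. For an integer $L\ge2$ and $y\in L\IZ^d$, define
\begin{equation}\label{2.1}
M=4L^d,\qquad D_y=B(y,4L),\qquad U_y=B(y,M),\qquad\ell_y=\langle\ov e_{D_y},L^u\rangle.
\end{equation}
We call $y$ \emph{open} if $\cV^u\cap B(y,L)$ has a component of diameter at least $L/5$, and any two components of $\cV^u\cap B(y,2L)$ of diameter at least $L/5$ are connected in $\cV^u\cap D_y$. We call $x\in y+[0,L)^d$ \emph{anchored} if $x\co{\cV^u}\partial_iB(x,L)$. Both properties depend only on $\cV^u\cap D_y$. Directly from the definitions,
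\begin{equation}\label{2.2}
\begin{array}{l}
\mbox{if $y_0,\dots,y_n$ is a path of open sites of $L\IZ^d$ and $x\in y_0+[0,L)^d$}\\
\mbox{is anchored, then $x$ is connected to $B(y_n,L)$ in $\cV^u$.}
\end{array}
\end{equation}

\begin{proposition}\label{prop:local}
Let $L\ge c(\gamma)$, $u>0$, $y\in L\IZ^d$ and $x\in y+[0,L)^d$. Let $\cG_y=\sigma(L^u_{x'};\,x'\notin U_y)$. Then, almost surely,
\begin{align}
\IP[\ell_y<\gamma\mbox{ and $y$ is not open}\mid\cG_y]&\le c'(\gamma)\,e^{-L^{c_1}},\label{2.3}\\
\IP[\ell_y<\gamma\mbox{ and $x$ is not anchored}\mid\cG_y]&\le1-2\theta.\label{2.4}
\end{align}
\end{proposition}

\begin{proof}
We drop the index $y$. After their first entrance in $U\cup\partial U$, the trajectories with label at most $u$ that meet this set are independent walks started on $\partial U$. Cut them at their successive visits to $\partial U$, and call \emph{passages} the pieces that meet $D$. Let $\cF\supseteq\cG_y$ record the whole configuration, except that only the endpoints of each passage are kept. The number $n$ of passages is $\cF$-measurable, and so is their order (by label, then by time).

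By the strong Markov property, the passages are independent given $\cF$. The core of a passage from $w$ to $w'$ has standard exponential holding times. Its skeleton equals a given path $(\pi_0,\dots,\pi_k)$ in $U$ with conditional probability proportional to
\[
P_w[H_D<\wt H_{\partial U},X_{H_D}=\pi_0]\;(2d)^{-k}\;P_{\pi_k}[T_U<\wt H_D,X_{T_U}=w'].
\]
We apply (\ref{1.5}) with $\kappa=L^{d-1}$ and compare with (\ref{1.6}). The $\Pi_D$-probability that a core leaves $U$ is at most $\max_{\partial U}h_D\le cL^{1-d}$. It follows that the conditional law of the core is at most $(1+cL^{1-d})\Pi_D$. Let $n_0=[\beta\,\capa(D)]\le cL^{d-2}$. Then, for large $L$,
\begin{equation}\label{2.5}
\mbox{given $\cF$, the first $n\wedge n_0$ cores have law at most $(1+c/L)\,\Pi_D^{\otimes(n\wedge n_0)}$.}
\end{equation}

Suppose that $n>n_0$. Then $\capa(D)\,\ell_y$ is at least the integral of $e_D$ along the first $n_0$ cores. Under $\Pi_D^{\otimes n_0}$ this is a sum of $n_0$ independent standard exponentials. Since $\gamma<\beta$, we get $\IP[\ell_y<\gamma\,|\,\cF]\le2e^{-c(\gamma)L^{d-2}}$, which gives both bounds in this case.

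Suppose that $n\le n_0$. Then $\cV^u\cap D$ is determined by the cores in (\ref{2.5}). We realize $\Pi_D^{\otimes n}$ as the law of the cores of the $n$ trajectories with the smallest labels that meet $D$, in an auxiliary interlacement process. Since $\beta<\alpha$, all these labels are at most $\alpha$, except with probability $e^{-c(\gamma)L^{d-2}}$. In that case the cores leave vacant the set $\cV^v\cap D$ of the auxiliary process, for some $v\in[0,\alpha]$, and this set contains its $\cV^\alpha\cap D$. By (\ref{1.9}) at scales $L$ and $2L$, under $\Pi_D^{\otimes n}$ the site $y$ is open except with probability $c(\gamma)e^{-L^{c_1}}$. Also, $x$ is anchored with probability at least $4\theta-e^{-c(\gamma)L^{d-2}}$. With (\ref{2.5}), both bounds follow for large $L$.
\end{proof}

\section{A coupling for the conditioned interlacements}
\label{sec:coupling}

In this section we describe the interlacements conditioned on disconnection in terms of three objects: a function of controlled energy, a set of controlled cardinality, and a sparse noise whose bounds do not involve the conditioning. The result is Proposition \ref{prop:coupling}.

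\medskip
We fix $u$ and $a$ with
\begin{equation}\label{3.1}
0<u<u_*,\qquad0<a<\sqrt{u_*}-\sqrt u,
\end{equation}
and we use Section 2 with $\gamma=\frac12((\sqrt u+a)^2+u_*)$. We use the notation (\ref{1.15}) with $M=4L^d$, and write $\Delta_z^+$ for the set of points within distance $4L$ of $\Delta_z$. The $3^d$ cosets of $3\IZ^d$ are called \emph{classes}. A finite set $T\subseteq\IZ^d$ is called \emph{sparse} if
\[
\sum_{z'\in T\setminus\{z\}}|z-z'|_\infty^{2-d}\le2\quad\mbox{for all }z\in T.
\]

We begin with a Gaussian estimate. Let $\psi$ be as in (\ref{1.10}), let $s=(g(0)/2)^{1/2}$, and set
\[
\|\psi\|_y=\langle\ov e_{D_y},\psi^2\rangle^{1/2},\qquad W_y(\psi)=|\langle\ov e_{D_y},\psi\rangle|+\big|\,\|\psi\|_y-s\,\big|.
\]
Given $\eta>0$, we say that $z$ is \emph{$\psi$-bad} if $W_y(\psi)>\eta$ for some $y\in\Delta_z\cap L\IZ^d$.

\begin{lemma}\label{lem:gauss}
If $L\ge c(\eta)$ and $T$ is sparse, the probability that all $z\in T$ are $\psi$-bad is at most $L^{-|T|}$.
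\end{lemma}

\begin{proof}
Pick $y_z\in\Delta_z\cap L\IZ^d$ for each $z\in T$, and write $D^z=D_{y_z}$. Consider the Gaussian vector $\xi_{z,x}=e_{D^z}(x)^{1/2}\psi_x$, indexed by the pairs $(z,x)$ with $z\in T$ and $e_{D^z}(x)>0$. Its covariance matrix is similar to the matrix with entries $\frac12g(x-x')e_{D^{z'}}(x')$, whose row sums are $\frac12\sum_{z'\in T}h_{D^{z'}}(x)$. For $x\in D^z$ and $|z-z'|_\infty\ge3$ one has $h_{D^{z'}}(x)\le c|z-z'|_\infty^{2-d}$. Since $T$ is sparse, the row sums are at most $c$, and so is the operator norm of the covariance.

Both $\langle\ov e_{D^z},\psi\rangle$ and $\|\psi\|_{y_z}$ are Lipschitz functions of $\xi_{z,\cdot}$ with constant $\capa(D_0)^{-1/2}$. By the Gaussian Poincar\'e inequality their variances are at most $cL^{2-d}$. The first has mean $0$ and the second has second moment $s^2$. Hence $W_{y_z}$ has expectation at most $cL^{(2-d)/2}\le\eta/2$. The sum $\sum_{z\in T}W_{y_z}$ is a Lipschitz function of $\xi$ with constant $2(|T|/\capa(D_0))^{1/2}$. By Gaussian concentration, it exceeds $\eta|T|$ with probability at most $\exp\{-c\eta^2L^{d-2}|T|\}$. There are $(M/L)^{d|T|}$ choices of the points $y_z$, and the claim follows.
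\end{proof}

The next lemma is a one-sided form of Marton's coupling \cite{Mar86}.

\begin{lemma}\label{lem:marton}
Let $0<p<p'\le1$. Let $P$ be a law on $\{0,1\}^n$ such that $P[\zeta_i=1\,|\,\zeta_1,\dots,\zeta_{i-1}]\le p$ for all $i$, and let $Q$ be any law. One can couple $\zeta\sim Q$ with independent Bernoulli$(p')$ variables $\wt\zeta_i$ in such a way that
\[
E\big[|\{i;\ \zeta_i>\wt\zeta_i\}|\big]\le\frac{\Ent(Q\,|\,P)}{2(p'-p)}.
\]
\end{lemma}

\begin{proof}
Let $p_i$ and $q_i$ be the conditional probabilities of $\zeta_i=1$ given $\zeta_1,\dots,\zeta_{i-1}$ under $P$ and $Q$. With independent uniform variables $V_i$, define recursively $\zeta_i=1\{V_i\le q_i\}$ and $\wt\zeta_i=1\{V_i\le p'\}$. The left side equals $\sum_iE[(q_i-p')_+]$. By the chain rule and Pinsker's inequality, $\Ent(Q|P)\ge2\sum_iE[(q_i-p_i)^2]$. Finally, $(q_i-p_i)^2\ge(p'-p)(q_i-p')_+$.
\end{proof}

We now consider a finite non-empty set $A$ and an integer $R$ with $A\subseteq B(0,R)$. We set
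\begin{equation}\label{3.2}
\cD_R=\{A\nc{\cV^u}\partial B(0,R)\},\qquad J=-\log\IP[\cD_R]<\infty.
\end{equation}
As $R\to\infty$, the events $\cD_R$ increase to $\{A\nc{\cV^u}\infty\}$.

\begin{proposition}\label{prop:coupling}
Let $L\ge c(u,a)$. For all $A$ and $R$ one can construct, under some probability $\IQ$, a random function $f$ on $\IZ^d$ tending to $0$ at infinity, random finite sets $S$ and $\cB$, and variables $Y_z$ indexed by $\{z;\,m(z)>0\}$, with the following properties, where $F=|\ov f+\sqrt u|-\sqrt u$.
\begin{itemize}
\item[{\rm i)}] $\IE_\IQ[\cE(f)]\le J$ and $\IE_\IQ[|S|]\le c(u,a,L)\,J$.
\item[{\rm ii)}] The $Y_z$ are Bernoulli$(\theta)$, and they are independent within each class.
\item[{\rm iii)}] $\IQ[T\subseteq\cB]\le(cL^{-c'})^{|T|}$ for every sparse $T$.
\item[{\rm iv)}] Almost surely, every infinite self-avoiding path in $\IZ^d\setminus\cB$ that starts at a point $z$ with $m(z)>0$ and $Y_z=1$ meets $S\cup\{F\ge a\}$.
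\item[{\rm v)}] There is a centered Gaussian field $\psi$ on $A$, with covariance $g/2$, such that for $x\in A$,
\[
\IE[L^u_x\,|\,\cD_R]=\IE_\IQ\big[(f(x)+\sqrt u)^2+2\psi_xf(x)\big].
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $I$ be the set of $z$ such that $\Delta_z$ meets $B(0,R+2M)$, and let $\Lambda=\bigcup_{z\in I}\Delta_z^+$. All fields below are restricted to the finite set $\Lambda$. Couplings that share a marginal can therefore be glued on one probability space, and we do so without further mention.

\medskip\noindent
\emph{The Gaussian part.} By (\ref{1.10}) we can realize $L^u$ together with two centered Gaussian fields $\psi',\psi''$ of covariance $g/2$, where $\psi'$ is independent of $L^u$, so that $L^u+\psi'^2=(\psi''+\sqrt u)^2$. The event $\cD_R$ is a function of $L^u$ on $\Lambda$. Let $\IQ$ be the conditional law given $\cD_R$. The law of $\psi'$ is unchanged. The law of any random variable under $\IQ$ has density at most $e^J$, hence relative entropy at most $J$, with respect to its unconditioned law.

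By (\ref{1.11}) we can write $\psi''=\psi+f$ under $\IQ$, where $\psi$ is centered Gaussian with covariance $g/2$ and $\IE_\IQ[\langle f,\Sigma^{-1}f\rangle]\le J$ for $\Sigma=(g(x-x'))_{x,x'\in\Lambda}$. We extend $f$ to $\IZ^d$ as $G(\Sigma^{-1}f)$. It tends to $0$ at infinity, and $\IE_\IQ[\cE(f)]\le J$ by (\ref{1.3}). Moreover,
\begin{equation}\label{3.3}
L^u=(\psi+f+\sqrt u)^2-\psi'^2\quad\mbox{on }\Lambda.
\end{equation}
Taking expectations gives v).

\medskip\noindent
\emph{The local part.} For $z\in I$, let $\zeta_z$ be the indicator of the event that some $y\in\Delta_z\cap L\IZ^d$ has $\ell_y<\gamma$ and is not open. When $m(z)>0$, fix $x_z\in A\cap\Delta_z$, and let $y_z\in\Delta_z\cap L\IZ^d$ satisfy $x_z\in y_z+[0,L)^d$. Let $\zeta'_z$ be the indicator of the event that $\ell_{y_z}<\gamma$ and $x_z$ is not anchored.

The variables $\zeta_z,\zeta'_z$ are functions of $L^u$ on $\Delta_z^+$. If $z'\ne z$ is in the class of $z$, then $\Delta_{z'}^+$ is disjoint from $U_y$ for all $y\in\Delta_z$. We apply Proposition \ref{prop:local}, with a union bound over $y$. Under $\IP$, given the other variables $\zeta_{z'}$ of its class, $\zeta_z$ equals $1$ with probability at most $1/L$. Likewise, $\zeta'_z$ equals $1$ with conditional probability at most $1-2\theta$.

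Lemma \ref{lem:marton}, applied in each class, provides under $\IQ$ Bernoulli$(2/L)$ variables $\wt\zeta_z$ and Bernoulli$(1-\theta)$ variables $\wt\zeta'_z$. Each of the two families is independent within each class, and the set
\[
S_1=\{z;\ \zeta_z>\wt\zeta_z\}\cup\{z;\ \zeta'_z>\wt\zeta'_z\}
\]
has expected cardinality at most $c(u,a,L)J$. We set $Y_z=1-\wt\zeta'_z$, so that ii) holds.

\medskip\noindent
\emph{The sets $S$ and $\cB$.} Let $\eta\in(0,s)$ be a small number depending on $u$ and $a$, chosen in (\ref{3.4}) below. Let $S_2$ be the set of $z\in I$ with $\max_{\Delta_z^+}|f-\ov f(z)|>\eta$. For $z\in S_2$, some edge in $\Delta_z^+$ has $|\nabla f|\ge c\eta/M$. Hence $|S_2|\le c(u,a,L)\cE(f)$, and i) holds with $S=S_1\cup S_2$.

Let $\cB$ be the set of $z\in I$ that are $\psi$-bad, or $\psi'$-bad, or have $\wt\zeta_z=1$. Splitting the last case by class, we write $\cB$ as a union of $3^d+2$ random sets. Each of them contains a given sparse set $T'$ with probability at most $(2/L)^{|T'|}$, by Lemma \ref{lem:gauss} or by independence. If a sparse set $T$ is contained in $\cB$, one of these sets contains a subset $T'\subseteq T$ with $|T'|\ge|T|/(3^d+2)$, and $T'$ is sparse. A union bound gives iii).

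\medskip\noindent
\emph{Proof of} iv). Let $z\in I\setminus(S\cup\cB)$ satisfy $F(z)<a$, and let $t=\ov f(z)+\sqrt u$, so that $|t|<\sqrt u+a$. For $y\in\Delta_z\cap L\IZ^d$ we have $\|\psi+t\|_y^2\le(s+\eta)^2+2\eta|t|+t^2$. By (\ref{3.3}),
\begin{equation}\label{3.4}
\ell_y\le(\|\psi+t\|_y+\eta)^2-(s-\eta)^2\le(\sqrt u+a)^2+c\eta<\gamma,
\end{equation}
when $\eta$ is small enough. Since $z\notin S\cup\cB$ we have $\zeta_z=0$, so every $y\in\Delta_z\cap L\IZ^d$ is open. If in addition $m(z)>0$ and $Y_z=1$, then $\zeta'_z=0$, so $x_z$ is anchored.

Suppose that a path starting at $z$ violates iv). Follow it up to its last point before it first leaves $I$. By the above and (\ref{2.2}), $x_z\in A$ is connected in $\cV^u$ to the complement of $B(0,R)$. This has $\IQ$-probability $0$.
\end{proof}

\section{The upper bound}

In this section we turn property iv) of Proposition \ref{prop:coupling} into a lower bound on $J$. We first show that the set $\cB$ can be avoided by short detours. We then prove the central inequality (\ref{4.4}), and deduce Theorem \ref{thm:upper}. We keep the setting of Section \ref{sec:coupling}.

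\medskip
For $w\in\cB$, let $\cK_w$ be the $*$-connected component of $w$ in $\cB$, and let $r_w=1+\max_{w'\in\cK_w}|w'-w|_\infty$. For $w\notin\cB$, let $r_w=0$. We define
\begin{equation}\label{4.1}
\sigma=\sum_{v\in\IZ^d}\ \sup_w\ \IQ\big[r_w\ge|v|_\infty\vee1\big]^{1/4}.
\end{equation}

\begin{lemma}\label{lem:sigma}
As $L\to\infty$, $\sigma$ tends to $0$ uniformly in $A$ and $R$.
\end{lemma}

\begin{proof}
We use embedded binary trees, as in \cite{Szn12a,Rat15}. Let $l_k=10^k$. For $v\in l_k\IZ^d$, say that a $*$-connected set $\cK$ \emph{crosses} $(k,v)$ if it meets both $B(v,l_k/2)$ and the complement of $B(v,l_k)$. If $\cK$ crosses $(k+1,v)$, it contains points at distances $5l_k$ and $10l_k$ from $v$. Let $v_1,v_2$ be nearest points of $l_k\IZ^d$ to these two. Then $\cK$ crosses $(k,v_1)$ and $(k,v_2)$, and we have $|v_i-v|_\infty\le l_{k+1}$ and $|v_1-v_2|_\infty\ge4l_k$.

Iterating from $(k,0)$, we obtain a binary tree whose $2^k$ leaves lie in $\cK$. There are at most $c^{2^k}$ possible trees. The leaves below a vertex of level $j$ lie within distance $\frac{10}9l_j$ of it. So two leaves whose last common ancestor has level $j+1$ are at distance at least $l_j$. Since $\sum_j2^jl_j^{-1}\le2$, the leaves form a sparse set. By iii), which is invariant under translations of $T$,
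\[
\IQ[r_w\ge l_k+2]\le(cL^{-c'})^{2^k}\quad\mbox{and}\quad\IQ[r_w\ge1]\le cL^{-c'}.
\]
Thus, for large $L$, $\sigma\le c\sum_{k\ge0}10^{kd}(cL^{-c'})^{2^k/4}$, which tends to $0$.
\end{proof}

Call $z$ \emph{enclosed} if, for some $w\in\cB$, every infinite self-avoiding path from $z$ meets $\cK_w$. In that case $\cK_w$ meets two opposite half-lines issued from $z$. Hence $r_{z+je}\ge j\vee1$ for some $j\ge0$, where $e$ is the first coordinate vector, and
\begin{equation}\label{4.2}
\IQ[z\mbox{ is enclosed}]\le\sigma.
\end{equation}
The exterior boundary of a finite $*$-connected set $\cK$ consists of the points that are $*$-adjacent to $\cK$ and are connected to infinity in $\IZ^d\setminus\cK$. It is connected in the nearest-neighbor sense, by a lemma of Kesten; see \cite{Tim13}. This implies the following.
\begin{equation}\label{4.3}
\begin{array}{l}
\mbox{Let $\pi$ be an infinite self-avoiding path from a point $z$ that is not enclosed.}\\
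\mbox{There is an infinite self-avoiding path from $z$ in $\IZ^d\setminus\cB$, each edge of which}\\
\mbox{belongs to $\pi$ or is contained in $B(w,r_w)$ for some $w\in\pi$.}
\end{array}
\end{equation}
Indeed, let $w$ be the first point of $\pi$ in $\cB$. The point of $\pi$ just before $w$, and the point just after the last visit to $\cK_w$, both lie in the exterior boundary of $\cK_w$. This boundary is contained in $B(w,r_w)\setminus\cB$. Join the two points inside it and repeat, finitely many times. Then erase loops.

\begin{proposition}\label{prop:key}
Let $\ve\in(0,1)$. There are $L$ and $c_2$, depending only on $u,a,\ve$, such that for all $A$ and $R$,
\begin{equation}\label{4.4}
\begin{split}
a\,\capa(A)+\IE_\IQ\big[\langle m,(a-F)_+\rangle\big]\le\ &(1+\ve)\sqrt{J\,\capa(A)}+\ve\,\capa(A)\\
&+c_2\big(J^{1/2}\chi(A)^{1/2}+J^{3/4}\chi(A)^{1/4}\big).
\end{split}
\end{equation}
\end{proposition}

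\begin{proof}
In this proof constants may depend on $u$ and $a$. We write $\chi=\chi(A)$ and assume that $L$ is so large that $\sigma\le1$. Define
\[
k(z)=a+(a-F(z))_+,\qquad\rho(b)=|\nabla F|(b)+2\sqrt{u_*}\,1\{b\cap S\ne\emptyset\}.
\]
Since $F\ge-\sqrt u$, we have $k\le2\sqrt{u_*}$. A path as in iv) has $\rho$-length at least $k(z)$. This is clear if it meets $S$. Otherwise, along the path, $F$ goes from $F(z)$ to a value at least $a$ and then tends to $0$.

\medskip\noindent
\emph{Integration against the current.} Only the points with $Y_z=1$ can be used as sources, so we give them a larger weight. Let $m'=mY/\theta$ and $\xi=m'-m$, both extended by $0$ where $m=0$. Set
\[
\Theta^0=\tfrac1{2d}|\nabla Gm|,\qquad\Theta^1=\tfrac1{2d}|\nabla G\xi|.
\]
For a non-negative function $\Theta$ on edges, let
\[
\cR\Theta(b)=\sum_w1\{b\subseteq B(w,r_w)\}\sum_{b'\ni w}\Theta(b'),
\]
and set $\Psi^i=\Theta^i+\cR\Theta^i$ for $i=0,1$. Let $\mu$ be the measure attached to $m'$ by Lemma \ref{lem:flow}. It uses the edge $b$ with mass at most $(\Theta^0+\Theta^1)(b)$, and visits $w$ with mass at most $\sum_{b'\ni w}(\Theta^0+\Theta^1)(b')$. By (\ref{4.3}), if $m'(\pi_0)>0$ and $\pi_0$ is not enclosed, then
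\[
k(\pi_0)\le\sum_{b\in\pi}\rho(b)+\sum_{w\in\pi}\ \sum_{b\subseteq B(w,r_w)}\rho(b).
\]
Integrating with respect to $\mu$, we find that almost surely
\begin{equation}\label{4.5}
\sum_zm'(z)\,k(z)\,1\{z\mbox{ is not enclosed}\}\le\sum_b\rho(b)\,\big(\Psi^0(b)+\Psi^1(b)\big).
\end{equation}

\noindent
\emph{Norm estimates.} Write $\|\Theta\|_p=\IE_\IQ[\sum_b\Theta(b)^p]^{1/p}$. For each edge $b$, the increment of $G\xi$ across $b$ is a linear combination of the bounded centered variables $Y_z/\theta-1$. These are independent within each of the $3^d$ classes. Bounding the fourth moment of each of the $3^d$ partial sums, we get
\[
\IE_\IQ[\Theta^1(b)^4]^{1/2}\le c\sum_zm(z)^2\,|\nabla g(\cdot-z)|(b)^2.
\]
Since $\cE(g)=g(0)$, Lemma \ref{lem:coarse} gives
\begin{equation}\label{4.6}
\|\Theta^1\|_2^2\le\sum_b\IE_\IQ[\Theta^1(b)^4]^{1/2}\le c(L)\,\chi.
\end{equation}
Let $t(w)=\sum_{b'\ni w}\Theta(b')$. If $x$ is an endpoint of $b$, then $\cR\Theta(b)\le\sum_v1\{r_{x+v}\ge|v|_\infty\vee1\}\,t(x+v)$. By Minkowski's inequality, for $p=2,4$,
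\[
\|\cR\Theta\|_p\le c\sum_v\Big(\sum_w\IE_\IQ\big[1\{r_w\ge|v|_\infty\vee1\}\,t(w)^p\big]\Big)^{1/p}.
\]
As $\Theta^0$ is deterministic, $\|\cR\Theta^0\|_p\le c\sigma\|\Theta^0\|_p$. For $\Theta^1$ and $p=2$, we apply the Cauchy--Schwarz inequality to the expectation and use (\ref{4.6}); this gives $\|\cR\Theta^1\|_2\le c(L)\sigma\chi^{1/2}$. With (\ref{1.3}) and (\ref{1.17}), we conclude that
\begin{equation}\label{4.7}
\|\Psi^0\|_2\le(1+c\sigma)\Big(\frac{\langle m,Gm\rangle}{2d}\Big)^{1/2},\qquad\|\Psi^0\|_4\le c(L)\chi^{1/4},\qquad\|\Psi^1\|_2\le c(L)\chi^{1/2}.
\end{equation}
Moreover $|\nabla F|\le|\nabla\ov f|$, so by i) and Lemma \ref{lem:coarse},
\begin{equation}\label{4.8}
\big\||\nabla F|\big\|_2^2\le2d\,M^{2-d}J,\qquad\IE_\IQ\big[|\{b;\,b\cap S\ne\emptyset\}|\big]\le c(L)J.
\end{equation}

\noindent
\emph{Conclusion.} By (\ref{4.7}), (\ref{4.8}) and H\"older's inequality, the expectation of the right side of (\ref{4.5}) is at most
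\[
(1+c\sigma)\big(J\,M^{2-d}\langle m,Gm\rangle\big)^{1/2}+c(L)\big(J^{1/2}\chi^{1/2}+J^{3/4}\chi^{1/4}\big).
\]
By (\ref{4.2}), the expectation of the left side is at least
\[
\IE_\IQ[\langle m,k\rangle]+\IE_\IQ[\langle\xi,k\rangle]-2\sqrt{u_*}\,\theta^{-1}\sigma\,\capa(A).
\]
The first term is the left side of (\ref{4.4}). For the second, note that $k=2a-F\wedge a$ and that $\xi$ is centered. Hence, by (\ref{1.3}), (\ref{4.6}) and (\ref{4.8}),
\[
\big|\IE_\IQ[\langle\xi,k\rangle]\big|\le\IE_\IQ[\cE(G\xi)]^{1/2}\,\IE_\IQ[\cE(F)]^{1/2}\le c(L)(J\chi)^{1/2}.
\]
The constants that multiply $\sigma$ do not depend on $L$. By Lemma \ref{lem:sigma} we can fix $L$ so that $(1+c\sigma)\sqrt{1+\ve}\le1+\ve$ and $2\sqrt{u_*}\,\theta^{-1}\sigma\le\ve$. Then (\ref{4.4}) follows from (\ref{1.16}).
\end{proof}

\begin{theorem}\label{thm:upper}
Let $0<u<u_*$ and $\ve>0$. For every finite set $A$,
\begin{align}
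\log\IP[A\nc{\cV^u}\infty]&\le-\big((\sqrt{u_*}-\sqrt u)^2-\ve\big)\capa(A)+c(u,\ve)\,\chi(A),\label{4.9}\\
\log\IP[A\nc{\cV^u}\infty]&\le-c(u)\,\capa(A).\label{4.10}
\end{align}
\end{theorem}

\begin{proof}
We may assume that $A$ is non-empty. Let $x=J/\capa(A)$ and $t=(\chi(A)/\capa(A))^{1/4}\le1$. By (\ref{4.4}),
\begin{equation}\label{4.11}
a\le(1+\ve)\sqrt x+\ve+c_2\,(x^{1/2}+x^{3/4})\,t.
\end{equation}
With $a=\frac12(\sqrt{u_*}-\sqrt u)$ and $\ve=\frac12(a\wedge1)$, this gives $x\ge c(u)$.

Now let $a$ and $\ve$ be general. If $x\le u_*$, then (\ref{4.11}) yields $\sqrt x\ge a-c\ve-c(u,a,\ve)t$. By Young's inequality,
\[
x\ge a^2-c\ve-c(u,a,\ve)\,t\ge a^2-c'\ve-c'(u,a,\ve)\,t^4.
\]
The last bound is obvious if $x>u_*$. Both lower bounds on $x$ are uniform in $R$. Let $R\to\infty$, take $a$ close to $\sqrt{u_*}-\sqrt u$, and rename $\ve$.
\end{proof}

\section{Tilted interlacements and the lower bound}

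In this section we prove the lower bound in (\ref{0.6}). We use the tilted interlacements of \cite{LS14}. Since $A$ has no distinguished scale, we block each point of $A$ at its own scale, namely its distance to the complement of $\wh A$, and combine these events by the FKG inequality. We keep track of the dependence on $u$, which is needed in Section 6.

\medskip
Let $0<\ve\le\frac12$, let $A$ be finite and non-empty, and let $C=\wh A$ be as in (\ref{1.12}). We set
\begin{equation}\label{5.1}
v=u_*+\ve,\qquad v'=u_*+\ve/2,\qquad0<u<v,\qquad\delta=\sqrt{u/v},\qquad\lambda=1-\delta,
\end{equation}
and define
\begin{equation}\label{5.2}
Z=\langle e_C,L^u\rangle,\qquad\wt\IP=\frac{e^{\lambda Z}}{\IE[e^{\lambda Z}]}\,\IP.
\end{equation}
Under $\wt\IP$, the trajectories with label at most $u$ form a Poisson point process with intensity $u\exp\{\lambda\int_\IR e_C(w_s)ds\}\,\nu(dw)$.

\begin{lemma}\label{lem:dom}
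There is an integer $\kappa$, with $2\le\kappa\le c(\ve)\delta^{-3}$, such that the following holds. If $r\ge1$ is an integer and $B(y,\kappa r+1)\subseteq C$, then $\cI^u\cap B(y,r)$ under $\wt\IP$ stochastically dominates $\cI^{v'}\cap B(y,r)$ under $\IP$.
\end{lemma}

\begin{proof}
Let $D=B(y,r)$ and $U=B(y,\kappa r)$. We use (\ref{1.6}) and the description below it, and bound from below by $1$ the tilt accumulated along the core. The tilted intensity of the cores with skeleton $(\pi_0,\dots,\pi_k)$ is then at least $q(\pi_0)(2d)^{-k}q(\pi_k)$, where
\[
q(x)=P_x[T_U<\wt H_D]\,\min_{z\in\partial U}\sqrt u\,E_z\big[e^{\lambda\tau_C},\,H_D=\infty\big].
\]
It suffices to show that the minimum is at least $\sqrt{v'}$, for then $q\ge\sqrt{v'}e_D$.

By (\ref{1.4}), $\sqrt u\,E_z[e^{\lambda\tau_C}]=\sqrt u/\delta=\sqrt v$ for all $z\in C$. As $C$ contains $\partial U$ and $D$, the strong Markov property gives, for $z\in\partial U$,
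\[
\sqrt u\,E_z[e^{\lambda\tau_C},H_D=\infty]=\sqrt v\,(1-\phi(z)),\quad\mbox{where }\phi(z)=E_z[e^{\lambda\tau_C(H_D)},H_D<\infty].
\]
Since $E_x[\tau_D]=1$ for $x\in D$, we have $\phi(z)\le E_z[\int_0^\infty e^{\lambda\tau_C(t)}e_D(X_t)dt]$. Expanding the exponential,
\[
\phi(z)\le\sum_{n\ge0}\lambda^n\sum_{w_1,\dots,w_n,x}g(z-w_1)\,e_C(w_1)\,g(w_1-w_2)\cdots e_C(w_n)\,g(w_n-x)\,e_D(x).
\]
One of the $n+1$ increments has length at least $d(z,D)/(n+1)$. We bound the corresponding Green function by (\ref{1.1}). We then sum over the $w_i$ on both sides of this increment, starting from it and using $Ge_C\le1$. The result is
\[
\phi(z)\le c\sum_{n\ge0}\lambda^n(n+1)^{d-1}\,\capa(D)\,d(z,D)^{2-d}\le c\,\delta^{-d}\kappa^{2-d}.
\]
Since $3(d-2)\ge d$, some $\kappa\le c(\ve)\delta^{-3}$ makes this smaller than $1-\sqrt{v'/v}$.
\end{proof}

We consider the event
\begin{equation}\label{5.3}
\wh\cD=\{A\nc{\cV^u}\partial_i\wh A\}\subseteq\{A\nc{\cV^u}\infty\}.
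\end{equation}
It is an increasing function of $\cI^u\cap C$.

\begin{proposition}\label{prop:tilt}
One has $\wt\IP[\wh\cD]\ge\exp\{-c(\ve)\,\delta^{-6d-1}\chi(A)\}$.
\end{proposition}

\begin{proof}
For $y\in A$, let $s_y$ be the largest integer $s\ge1$ with $B(y,\kappa s+1)\subseteq C$, and let $s_y=0$ if there is none. Let $G_y=\{y\nc{\cV^u}\partial_iB(y,s_y)\}$, which is $\{y\in\cI^u\}$ when $s_y=0$. These events are increasing, and their intersection is contained in $\wh\cD$.

The tilt only increases the intensity, so $\wt\IP[G_y]\ge\IP[y\in\cI^u]=1-e^{-u/g(0)}\ge c\delta^2$. By Lemma \ref{lem:dom} and (\ref{1.8}), $\wt\IP[G_y]\ge1-c(\ve)\exp\{-s_y^{c_1}\}$. Using the first bound for $s_y\le c'(\ve)$ and the second otherwise, we get
\[
-\log\wt\IP[G_y]\le c(\ve)\,\delta^{-1}\exp\{-s_y^{c_1}\}.
\]
The distance from $y$ to the complement of $C$ is at most $2\kappa(s_y+1)$. The FKG inequality for Poisson processes (Theorem 20.4 of \cite{LP17}) and (\ref{1.13}) now give
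\[
-\log\wt\IP[\wh\cD]\le c(\ve)\,\delta^{-1}\sum_{s\ge0}e^{-s^{c_1}}\big(\kappa(s+1)\big)^{2d}\chi(A)\le c(\ve)\,\delta^{-6d-1}\chi(A).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:lower}
Let $0<u<u_*$ and $0<\ve\le\frac12$. For every finite non-empty set $A$,
\begin{equation}\label{5.4}
\log\IP[A\nc{\cV^u}\partial_i\wh A]\ge-\big((\sqrt{u_*}-\sqrt u)^2+c\ve\big)\capa(A)-c(u,\ve)\,\chi(A).
\end{equation}
\end{theorem}

\begin{proof}
Let $1<p<1/\lambda$. By H\"older's inequality, $\wt\IP[\wh\cD]\le\IP[\wh\cD]^{1-1/p}\,\IE[e^{p\lambda Z}]^{1/p}/\IE[e^{\lambda Z}]$. By (\ref{1.7}) this reads
\[
\log\IP[\wh\cD]\ge\frac p{p-1}\log\wt\IP[\wh\cD]-\frac{u\,p\,\lambda^2}{(1-p\lambda)(1-\lambda)}\,\capa(C).
\]
As $p\downarrow1$, the coefficient of $\capa(C)$ tends to $u\lambda^2/\delta^2=(\sqrt v-\sqrt u)^2$. Choose $p=p(u,\ve)$ so that it is within $\ve$ of this limit. The claim follows from Proposition \ref{prop:tilt} and $\capa(C)\le\capa(A)/(1-\ve)$.
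\end{proof}

Theorems \ref{thm:upper} and \ref{thm:lower}, together with $\chi(A)\le\capa(A)$, prove (\ref{0.6}), (\ref{0.7}) and (\ref{0.8}).

\section{Disconnection by simple random walk}

In this section we prove (\ref{0.9}). The upper bound comes from the coupling used in Corollary 6.4 of \cite{Szn17}. For the lower bound we link the trajectories of interlacements at a low level into a single walk. Li \cite{Li26} obtained the lower bound for macroscopic sets from interlacements in a related way, also by means of H\"older's inequality. Here the level depends on the set, and the trajectories are linked through the functional $\tau_C$.

\begin{theorem}\label{thm:walk}
For $\ve>0$, $x\in\IZ^d$, and every finite set $A$,
\begin{equation}\label{6.1}
P_x[A\nc{\cV}\infty]\le c(\ve)\exp\big\{-(u_*-\ve)\,\capa(A)+c(\ve)\,\chi(A)\big\}.
\end{equation}
Let $A_n\subseteq B(0,N_n)$ be non-empty, with $N_n\ge1$, and let $\Gamma_n=\log(2+N_n^{d-2}/\capa(A_n))$. If $\Gamma_n^{7d}\chi(A_n)/\capa(A_n)\to0$, then
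\begin{equation}\label{6.2}
\log P_0[A_n\nc{\cV}\infty]\sim-u_*\,\capa(A_n).
\end{equation}
\end{theorem}

\begin{proof}
Given that $x\in\cI^u$, the set $\cI^u$ contains the range of a walk with law $P_x$. Hence
\[
P_x[A\nc{\cV}\infty]\le(1-e^{-u/g(0)})^{-1}\,\IP[A\nc{\cV^u}\infty],
\]
and (\ref{6.1}) follows from (\ref{4.9}) with a small $u=u(\ve)$. By (\ref{1.2}), the assumption on $A_n$ implies that $\capa(A_n)/\Gamma_n\to\infty$. So (\ref{6.1}) gives the upper bound in (\ref{6.2}).

For the lower bound we drop the index $n$. Fix an integer $p\ge2$ and $\ve\in(0,\frac12]$. We use Section 5 with $\delta=\ve/\Gamma<1$, that is, with $u=\delta^2v$. We regard $\wh\cD$ as a property of an arbitrary trace in $C$. By Proposition \ref{prop:tilt} and $6d+2\le7d$,
\begin{equation}\label{6.3}
-\log\wt\IP[\wh\cD]=o(\delta\,\capa(A)),\qquad\delta\,\capa(A)\to\infty.
\end{equation}
Let $\cN$ be the number of trajectories with label at most $u$ that meet $C$. Under $\wt\IP$ it is Poisson with mean $\delta v\,\capa(C)$, and $Z$ is a sum of $\cN$ independent exponentials with mean $1/\delta$. Set
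\[
k=[2\delta v\,\capa(C)],\qquad t=(1+\ve)\,v\,\capa(C).
\]
The exponential Chebyshev inequality gives $\wt\IP[\cN>k\mbox{ or }Z>t]\le2e^{-c(\ve)\delta\,\capa(A)}$. By (\ref{6.3}), this is eventually at most $\frac12\wt\IP[\wh\cD]$. The density in (\ref{5.2}) is at most $e^Z$, and $\wh\cD$ is increasing. Therefore
\begin{equation}\label{6.4}
\tfrac12\,\wt\IP[\wh\cD]\le e^t\,\IP[\wh\cD,\,\cN\le k]\le e^t\,\Pi_C^{\otimes k}[\wh\cD].
\end{equation}

We now link $k$ cores into one walk. By (\ref{1.6}), for any non-negative functional $\Phi$ of a path of finite duration,
\[
\capa(C)\int\Phi\,d\Pi_C=\sum_xe_C(x)\int_0^\infty E_x\big[\Phi(X_{[0,s]})\,e_C(X_s)\big]\,ds.
\]
Let $g_0$ be the minimum of $g(x-x')$ over $x,x'\in C\cup\{0\}$. Apply the Markov property, and bound from below by $g_0$ the Green function attached to each of the $k$ gaps before the times $s_i$. This gives
\[
\big(g_0\,\capa(C)\big)^k\,\Pi_C^{\otimes k}[\wh\cD]\le E_0\Big[\int\prod_{i=1}^ke_C(X_{s_i})\,e_C(X_{t_i})\ 1\Big\{\bigcup_iX_{[s_i,t_i]}\mbox{ satisfies }\wh\cD\Big\}\,ds\,dt\Big],
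\]
where the integral is over $0<s_1<t_1<\dots<s_k<t_k$. The right side is at most
\begin{equation}\label{6.5}
E_0\Big[\frac{\tau_C^{2k}}{(2k)!},\ A\nc{\cV}\partial_iC\Big]\le P_0[A\nc{\cV}\partial_iC]^{1-1/p}\,\frac{((2kp)!)^{1/p}}{(2k)!}\le P_0[A\nc{\cV}\partial_iC]^{1-1/p}\,p^{2k}.
\end{equation}
Here we used H\"older's inequality and the bound $E_0[\tau_C^j]\le j!$, which follows from (\ref{1.4}).

Since $h_A\ge\frac12$ on $C$, we have $C\subseteq B(0,cN)$ by (\ref{1.1}). Hence $-\log(g_0\,\capa(C))\le c\Gamma$. Combining (\ref{6.3})--(\ref{6.5}), we obtain
\[
\Big(1-\frac1p\Big)\log P_0[A\nc{\cV}\partial_iC]\ge-t-k\,(2\log p+c\Gamma)-o(\capa(A)).
\]
We have $t\le(u_*+c\ve)\capa(A)$ and $k\le c\ve\,\capa(A)/\Gamma$. So the right side is at least $-(u_*+c\ve\log p+o(1))\capa(A)$. Letting $\ve\to0$ and then $p\to\infty$ completes the proof.
\end{proof}

\begin{remark}
Diffuseness alone does not imply (\ref{6.2}). For $R\ge n$, a walk that avoids $B(x,R)$ and disconnects $B(x,n)$ from infinity also disconnects $B(x,R)$. Hence
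\[
P_0[B(x,n)\nc{\cV}\infty]\le P_0[H_{B(x,R)}<\infty]+P_0[B(x,R)\nc{\cV}\infty].
\]
By (\ref{6.1}) and (\ref{1.14}), the right side can be made arbitrarily small by taking $R$ and then $|x|$ large. We have not tried to optimize the exponent $7d$. \hfill$\square$
\end{remark}

\section{Applications and complements}

In this section we derive the three applications announced in the Introduction, and show that (\ref{0.7}) fails without the assumption of diffuseness.

\begin{corollary}\label{cor:compact}
The limits (\ref{0.2}) and (\ref{0.3}) hold for every non-empty compact set $K\subseteq\IR^d$, with $K_N$ as in (\ref{0.4}).
\end{corollary}

\begin{proof}
We first check that
\begin{equation}\label{7.1}
\lim_NN^{2-d}\capa(K_N)=\lim_NN^{2-d}\capa(K_N\cup\partial K_N)=\tfrac1d\,\capa_{\IR^d}(K).
\end{equation}
Let $\phi$ be smooth, compactly supported, and equal to $1$ near $K$. For large $N$, $\capa(K_N\cup\partial K_N)\le\cE(\phi(\cdot/N))$, and $N^{2-d}\cE(\phi(\cdot/N))\to\frac1{2d}\int|\nabla\phi|^2$. The infimum of $\frac12\int|\nabla\phi|^2$ over such $\phi$ is $\capa_{\IR^d}(K)$. This gives the upper bounds in (\ref{7.1}).

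If $\capa_{\IR^d}(K)>0$, let $\mu$ be the normalized equilibrium measure of $K$. Let $\mu_N$ be its image under $x\mapsto[Nx]$, the coordinatewise integer part. It is carried by $K_N$. By (\ref{1.1}), $N^{d-2}g([Nx]-[Nx'])$ is at most $c\,g_{\IR^d}(x-x')$, and converges to $d\,g_{\IR^d}(x-x')$. By dominated convergence, $N^{d-2}\langle\mu_N,G\mu_N\rangle\to d/\capa_{\IR^d}(K)$. Since $\capa(K_N)\ge1/\langle\mu_N,G\mu_N\rangle$, (\ref{7.1}) follows.

By (\ref{7.1}) and (\ref{1.14}), $\chi(K_N)=o(N^{d-2})$. So (\ref{0.2}) follows from (\ref{0.6}). If $\capa_{\IR^d}(K)>0$, the factors $\Gamma_N$ are bounded and (\ref{0.3}) follows from (\ref{6.2}). If $\capa_{\IR^d}(K)=0$, we apply the previous case to closed neighborhoods of $K$, whose capacities are positive and arbitrarily small, and use monotonicity.
\end{proof}

\begin{remark}
The same limits hold for disconnection from $\partial_iB(0,bN)$ when $K\subseteq(-b,b)^d$. Indeed, our lower bounds concern disconnection from $\partial_i\wh{K_N}$, and $\wh{K_N}\subseteq B(0,bN)$ when $\ve$ is small and $N$ is large. When $\capa_{\IR^d}(\mathring K)=\capa_{\IR^d}(K)$, one may replace $K_N$ by $(NK)\cap\IZ^d$, since for large $N$ this set contains the blow-up of any given compact subset of $\mathring K$. \hfill$\square$
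\end{remark}

\begin{corollary}\label{cor:connected}
Let $d=3$, and let $A_n$ be finite connected sets containing $0$, with $|A_n|\to\infty$. Then, for $0<u<u_*$,
\[
\log\IP[A_n\nc{\cV^u}\infty]\sim-(\sqrt{u_*}-\sqrt u)^2\,\capa(A_n)\quad\mbox{and}\quad\log P_0[A_n\nc{\cV}\infty]\sim-u_*\,\capa(A_n).
\]
\end{corollary}

\begin{proof}
Let $A\ni0$ be connected, with large diameter $N$, and let $x\in A$. For $1\le k\le N/2$ pick $x_k\in A$ at distance $k$ from $x$. For $j\ge2$ with $2^j\le N/2$, let $A^j=\{x_k;\ 2^{j-1}<k\le2^j\}$. By (\ref{1.1}), $G1_{A^j}\le cj$ everywhere. In particular $\capa(A^j)\ge c2^j/j$, so $\capa(A)\ge cN/\log N$.

A walk started in $B(x,2^j)$ spends an expected time at least $c$ in $A^j$ before leaving $B(x,2^{j+1}-1)$. It therefore hits $A^j$ before that exit with probability at least $c/j$. By the strong Markov property,
\[
e_A(x)\le\prod_j(1-c/j)\le c'(\log N)^{-c}.
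\]
Thus $\chi(A)/\capa(A)\le c'(\log N)^{-c}$, while $\log(2+N/\capa(A))\le c\log\log N$. So (\ref{0.7}) and (\ref{6.2}) apply.
\end{proof}

Next, we show that the term $\chi(A)$ cannot be removed from (\ref{0.6}).

\begin{proposition}\label{prop:counter}
For every $d\ge3$ and $0<u<u_*$, there are finite sets $A_n$ with $\capa(A_n)\to\infty$ such that $-\log\IP[A_n\nc{\cV^u}\infty]/\capa(A_n)$ converges to a limit different from $(\sqrt{u_*}-\sqrt u)^2$.
\end{proposition}

\begin{proof}
Let $s=(\sqrt{u_*}-\sqrt u)^2$, and let $O$ consist of $0$ and its neighbors. Suppose that $\IP[A\nc{\cV^u}\infty]=e^{-s\,\capa(A)}$ for all $A\subseteq O$. The right side is $\IP[A\subseteq\cV^s]$. By inclusion--exclusion, the set of points of $O$ that are not connected to infinity in $\cV^u$ would then have the law of $\cV^s\cap O$. By (\ref{1.6}), the latter set equals $\{0\}$ with positive probability. The former never does: if all neighbors of $0$ lie in infinite components of $\cV^u$, then no trajectory visits $0$, and $0$ lies in an infinite component too.

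Hence $\IP[A\nc{\cV^u}\infty]=e^{-s'\capa(A)}$ for some non-empty $A\subseteq O$ and some $s'\ne s$. The law of $\cV^u$ is mixing under translations (see Section 2 of \cite{Szn10}), and capacity is asymptotically additive for distant sets. Adding translates of $A$ one at a time, each far from the previous ones, we obtain unions $A_n$ of $n$ translates such that $\capa(A_n)=n\,\capa(A)+O(1)$ and $\log\IP[A_n\nc{\cV^u}\infty]=-ns'\capa(A)+O(1)$.
\end{proof}

Finally, we describe the conditioned interlacements. For $0<u<u_*$ and a finite set $A$, let
\[
\wt\IP_A=\frac{e^{\lambda\langle e_A,L^u\rangle}}{\IE[e^{\lambda\langle e_A,L^u\rangle}]}\,\IP,\qquad\mbox{where now }\lambda=1-\sqrt{u/u_*}.
\]
These are the tilted interlacements of \cite{LS14} with profile $(\sqrt u+(\sqrt{u_*}-\sqrt u)h_A)^2$.

\begin{theorem}\label{thm:gibbs}
For $0<u<u_*$ and every diffuse sequence $A_n$,
\begin{equation}\label{7.2}
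\Ent\big(\IP[\,\cdot\mid A_n\nc{\cV^u}\infty]\ \big|\ \wt\IP_{A_n}\big)=o(\capa(A_n)).
\end{equation}
\end{theorem}

\begin{proof}
We drop the index $n$ and write $\cD=\{A\nc{\cV^u}\infty\}$. By (\ref{1.7}) and (\ref{0.7}), the left side of (\ref{7.2}) equals
\[
-\log\IP[\cD]-\lambda\,\IE[\langle e_A,L^u\rangle\,|\,\cD]+\frac{u\lambda}{1-\lambda}\,\capa(A)=\lambda\,\capa(A)\big(u_*-\IE[\langle\ov e_A,L^u\rangle\,|\,\cD]+o(1)\big).
\]
It is non-negative, so it suffices to show that $\liminf\IE[\langle\ov e_A,L^u\rangle\,|\,\cD]\ge u_*$.

Let $\ve>0$ be small and $a=\sqrt{u_*}-\sqrt u-\ve$. We use Propositions \ref{prop:coupling} and \ref{prop:key}. By (\ref{0.7}), for large $n$ and all sufficiently large $R$, we have $J\le(a+2\ve)^2\capa(A)$. The error terms below are uniform in such $R$. By (\ref{4.4}),
\begin{equation}\label{7.3}
\IE_\IQ[\langle m,(a-F)_+\rangle]\le(c\ve+o(1))\,\capa(A).
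\end{equation}
For $x\in\Delta_z$ we have $|f(x)+\sqrt u|\ge\sqrt u+a-(a-F(z))_+-|f(x)-\ov f(z)|$. By convexity,
\begin{equation}\label{7.4}
(f(x)+\sqrt u)^2\ge(\sqrt u+a)^2-2\sqrt{u_*}\,\big((a-F(z))_++|f(x)-\ov f(z)|\big).
\end{equation}
The Poincar\'e inequality in each $\Delta_z$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{7.5}
\IE_\IQ\Big[\sum_z\sum_{x\in\Delta_z}e_A(x)\,|f(x)-\ov f(z)|\Big]\le c(L)\,(J\chi(A))^{1/2}=o(\capa(A)).
\end{equation}
Moreover, by (\ref{1.3}),
\begin{equation}\label{7.6}
\IE_\IQ[\langle e_A\psi,f\rangle]^2\le\frac J2\sum_{x,x'}e_A(x)\,e_A(x')\,g(x-x')^2=o(\capa(A)^2).
\end{equation}
The last step holds because, for every $r\ge1$, the sum is at most $cr^{2-d}\capa(A)+cr^d\chi(A)$. Inserting (\ref{7.3})--(\ref{7.6}) in property v) of Proposition \ref{prop:coupling}, we find that $\IE[\langle\ov e_A,L^u\rangle\,|\,\cD_R]\ge u_*-c\ve-o(1)$. Let $R\to\infty$ by monotone convergence, then $n\to\infty$, and then $\ve\to0$.
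\end{proof}

\begin{remark}
1) By (\ref{7.2}) and the entropy inequality, events whose $\wt\IP_{A_n}$-probability decays exponentially in $\capa(A_n)$ have conditional probability tending to $0$ given disconnection.

\medskip\noindent
2) Several questions remain. Our argument gives no rate of convergence in (\ref{0.7}); this would require control of the constants in (\ref{1.8}) and (\ref{1.9}) near $u_*$. For sequences that are not diffuse we only determine the order of the cost, see (\ref{0.8}). For $d\ge4$, we do not know whether (\ref{6.2}) holds for every diffuse sequence of connected sets containing the origin. \hfill$\square$
\end{remark}

\begin{thebibliography}{99}

\bibitem{AP18} C.~Alves and S.~Popov. Conditional decoupling of random interlacements. {\it ALEA Lat. Am. J. Probab. Math. Stat.}, 15:1027--1063, 2018.

\bibitem{AP96} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. {\it Ann. Probab.}, 24:1036--1048, 1996.

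\bibitem{CMN26} A.~Chiarini, S.~Muirhead and M.~Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062, 2026.

\bibitem{CN20} A.~Chiarini and M.~Nitzschner. Entropic repulsion for the occupation-time field of random interlacements conditioned on disconnection. {\it Ann. Probab.}, 48:1317--1351, 2020.

\bibitem{DGRST} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919, 2023.

\bibitem{GRS} S.~Goswami, P.-F.~Rodriguez and Y.~Shulzhenko. Strong local uniqueness for the vacant set of random interlacements. arXiv:2503.14497, 2025.

\bibitem{LP17} G.~Last and M.~Penrose. {\it Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{Law91} G.~F.~Lawler. {\it Intersections of Random Walks}. Birkh\"auser, 1991.

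\bibitem{Li17} X.~Li. A lower bound for disconnection by simple random walk. {\it Ann. Probab.}, 45:879--931, 2017.

\bibitem{Li26} X.~Li. A short proof of the lower bound for disconnection by simple random walk. arXiv:2612.08989, 2026.

\bibitem{LS14} X.~Li and A.-S.~Sznitman. A lower bound for disconnection by random interlacements. {\it Electron. J. Probab.}, 19(17):1--26, 2014.

\bibitem{LP16} R.~Lyons and Y.~Peres. {\it Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{Mar86} K.~Marton. A simple proof of the blowing-up lemma. {\it IEEE Trans. Inform. Theory}, 32:445--446, 1986.

\bibitem{NS20} M.~Nitzschner and A.-S.~Sznitman. Solidification of porous interfaces and disconnection. {\it J. Eur. Math. Soc.}, 22:2629--2672, 2020.

\bibitem{PS22} C.~Panagiotis and F.~Severo. Analyticity of Gaussian free field percolation observables. {\it Comm. Math. Phys.}, 396:187--223, 2022.

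\bibitem{Rat15} B.~R\'ath. A short proof of the phase transition for the vacant set of random interlacements. {\it Electron. Commun. Probab.}, 20(3), 2015.

\bibitem{Szn10} A.-S.~Sznitman. Vacant set of random interlacements and percolation. {\it Ann. of Math.}, 171:2039--2087, 2010.

\bibitem{Szn12a} A.-S.~Sznitman. Decoupling inequalities and interlacement percolation on $G\times\IZ$. {\it Invent. Math.}, 187:645--706, 2012.

\bibitem{Szn12b} A.-S.~Sznitman. An isomorphism theorem for random interlacements. {\it Electron. Commun. Probab.}, 17(9), 2012.

\bibitem{Szn15} A.-S.~Sznitman. Disconnection and level-set percolation for the Gaussian free field. {\it J. Math. Soc. Japan}, 67:1801--1843, 2015.

\bibitem{Szn17} A.-S.~Sznitman. Disconnection, random walks, and random interlacements. {\it Probab. Theory Related Fields}, 167:1--44, 2017. arXiv:1412.3960.

\bibitem{Tal96} M.~Talagrand. Transportation cost for Gaussian and other product measures. {\it Geom. Funct. Anal.}, 6:587--600, 1996.

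\bibitem{Tim13} \'A.~Tim\'ar. Boundary-connectivity via graph theory. {\it Proc. Amer. Math. Soc.}, 141:475--480, 2013.

\end{thebibliography}

\end{document}
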